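\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\He}{\mathbf{H}^1}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\N}[1]{\left\lVert#1\right\rVert}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\ci}[1]{\mathscr{#1}}

\title{The equivariant CR Yamabe problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact strictly pseudoconvex CR manifold or orbifold of dimension three has a contact form of constant Webster curvature which is invariant under any given compact group of CR automorphisms. This settles the equivariant CR Yamabe conjecture in dimension three.

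No embeddability is assumed. The pseudohermitian mass may therefore be negative, in which case minimizers may not exist and the CR Yamabe flow may diverge. The proof is a barycenter argument along a closed Reeb orbit of largest isotropy, combined with a Morse index estimate which shows that concentration at other points cannot interfere with it.
\end{abstract}
\maketitle

\section{Introduction}

By the solution of the Yamabe problem, every conformal class on a closed manifold contains a metric of constant scalar curvature. It is natural to ask whether this metric can be chosen to respect the symmetries of the class. The question goes back to Lichnerowicz, and Hebey and Vaugon \cite{HV} approached it by minimizing the Yamabe functional among invariant metrics; see also \cite{Ma}. As in the problem without symmetries, the positivity of the mass is a crucial ingredient. For a finite group the question is a special case of the Yamabe problem on orbifolds. On a general orbifold the mass need not be positive, and Viaclovsky \cite{V} found four-dimensional orbifolds on which the Yamabe problem has no solution at all.

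\vspace{3mm}

In CR geometry the corresponding problem is to find a contact form of constant Webster curvature on a compact strictly pseudoconvex CR manifold. It was solved by Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{G}, and Gamara and Yacoub \cite{GY}.

Dimension three is special, because there negative mass occurs on smooth manifolds. By the work of Cheng, Malchiodi and Yang \cite{CMY1} and Takeuchi \cite{T}, the pseudohermitian mass is nonnegative for embeddable structures. On the Rossi spheres with small nonzero parameter, which are not embeddable, it is negative and the CR Yamabe functional has no minimizer \cite{CMY2}. Afeltra and Pinamonti \cite{AP} used these spheres to produce a noncompact set of solutions. Afeltra, Ho and Pinamonti \cite{AHP2} showed that the CR Yamabe flow on them can fail to converge.

The equivariant CR Yamabe problem was introduced by Ho \cite{Ho}. It is stated as a conjecture in \cite{AHP1}: for every compact group $G$ of pseudohermitian transformations, there is a $G$-invariant contact form of constant Webster curvature. Ho obtained a solution when the invariant infimum of the functional lies strictly below the level of concentration on a smallest orbit; see \cite{AHP1,LST} for related results. In dimension three this inequality can fail. For instance, $(z_1,z_2)\mapsto(-z_1,z_2)$ is an automorphism of the Rossi spheres with fixed points, so by \cite{CMY2} the invariant infimum equals that of the standard sphere and is not attained.

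Thus neither minimization nor the flow can be relied on, and Viaclovsky's examples suggest that negative mass together with symmetry might rule out solutions altogether. We show that this does not happen.

\begin{theorem}\label{MainTheorem}
Let $M$ be a compact connected strictly pseudoconvex CR manifold or orbifold of dimension three, and let $G$ be a compact Lie group acting on $M$ by CR automorphisms. Then $M$ has a $G$-invariant contact form of constant Webster curvature.
\end{theorem}

For $G$ trivial this solves the CR Yamabe problem on all compact three-dimensional orbifolds. To our knowledge this is new even for embeddable ones. By a theorem of Schoen \cite{S}, the CR automorphism group of a compact strictly pseudoconvex manifold other than the sphere is compact. Hence Theorem \ref{MainTheorem} also answers the CR version of Lichnerowicz's question.

\begin{corollary}
Every compact connected strictly pseudoconvex CR three-manifold other than the standard sphere has a contact form of constant Webster curvature which is preserved by all its CR automorphisms.
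\end{corollary}

Let us outline the proof. An automorphism which fixes a point and preserves a contact form also fixes the Reeb orbit through that point. So, unlike in Viaclovsky's examples, points of nontrivial isotropy are never isolated. The cheapest bubbles, of energy $a$ say, form along circles. We place $k$ bubbles on one such circle and obtain a $(2k-1)$-sphere of test functions. Following Bahri and Coron \cite{BC}, we try to show by induction on $k$ that, in the absence of solutions, this sphere is homologically nontrivial at level $ka$.

The classical induction uses the fact that compactness holds between the levels $(k-1)a$ and $ka$. Here this is false, as one sees already for a group with stabilizers of orders $2$ and $3$. Bubbles on other orbits produce intermediate levels, at which our class might die. We exclude this by counting dimensions. A bubble on a circle costs at least $a$ and contributes at most $2$ to the Morse index. A bubble at a regular point costs at least $2a$ and contributes at most $4$. After removing the direction of constant multiples, the index below level $ka$ is at most $2k-3$, whereas killing the class takes index $2k-2$.

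The count has no room to spare, and for the usual subcritical approximation it can fail by one, in the direction of a simultaneous dilation of all the bubbles. We remove this direction by letting the exponent depend on the function. A last difficulty is that a regular bubble can move onto the singular circle and split there. It is handled by taking coefficients modulo a prime which divides the order of the isotropy group.

The barycenter method was brought to CR geometry in \cite{G,GY}, and we quote those papers for free actions of finite groups. Our blow-up analysis follows the scheme of Schoen and Li--Zhu \cite{LZ}, carried out on CR manifolds in \cite{A,ATWZ}. The relation between the Morse index and a matrix of Green functions is due to Bahri, Li and Rey \cite{BLR}; see also \cite{CKL}, and \cite{X} for domains in the Heisenberg group. The dimension count is specific to dimension three, and we make no claim about the conjecture in higher dimensions.

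\section{Preliminaries in CR geometry}\label{Section2}

We refer to \cite{DT} for the basic notions. All CR structures are three-dimensional and strictly pseudoconvex, and all contact forms have positive Levi form. A contact form $\theta$ determines the Reeb field, the volume $dV=\theta\wedge d\theta$, the Carnot--Carath\'eodory distance $d$, the Webster curvature $R$, and the conformal sublaplacian $L=-4\Delta_b+R$. One has
$$L_{f^2\theta}(u/f)=f^{-3}L_\theta u,$$
so $u^2\theta$ has Webster curvature $1$ exactly when $Lu=u^3$. We use freely the Harnack inequality, the strong maximum principle and the subelliptic regularity estimates for $L$; see \cite{FS,JL1,A}.

On the Heisenberg group $\He=\C\times\R$ we denote by $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$ the dilations, by $\Xi$ their generator, by $\rho=(|z|^4+t^2)^{1/4}$ the Kor\'anyi norm, and by $B_r$ its balls. Let $X,Y$ be the standard left-invariant horizontal fields. We write $X_I$ for a product of $X,Y,\de_t$, and $|I|$ for its order, where $\de_t$ counts twice. The conformal sublaplacian $L_0$ of $\He$ satisfies $L_0\Xi=(\Xi+2)L_0$, and its fundamental solution $\Phi$ is a positive multiple of $\rho^{-2}$.

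By \cite{JL2}, the positive solutions of $L_0U=U^3$ in $L^4$ are the translates of the bubbles $U_\e=\e^{-1}U\circ\delta_{1/\e}$, where $U=c\,((1+|z|^2)^2+t^2)^{-1/2}$. We put
$$S=\int U^4,\qquad b=\int U^3,\qquad \Psi=\Xi U+U.$$
Note that $U/\Phi\to b$ at infinity. The first two eigenvalues of the problem $L_0V=\lambda U^2V$, for $V$ of finite energy, are $1$ and $3$; see \cite{F} and \cite[Lemma 5]{MU}. The first eigenspace is spanned by $U$. The second is spanned by $\Psi$ and by the three \emph{translation modes}, that is, the derivatives of $U$ along right-invariant fields. One translation mode is $\de_tU$. The other two span a plane on which the rotations $z\mapsto e^{i\phi}z$ act in the standard way.

If $\de_n$ is the conormal derivative of $L_0$, we set
$$\W_r(f,h)=\int_{\de B_r}(f\,\de_nh-h\,\de_nf).$$
For smooth $f,h$ this equals $\int_{B_r}(hL_0f-fL_0h)$. We have $\W_r(\Phi,1)=1$. Therefore, if the remainders may be differentiated,
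\begin{equation}\label{Wronskian}
\lim_{r\to0}\W_r\big(\alpha\Phi+A+O(\rho),\ \alpha'\Phi+A'+O(\rho)\big)=\alpha A'-\alpha'A.
\end{equation}

\vspace{3mm}

A CR orbifold $M$ is modeled near each point $x$ on the quotient of a CR manifold by a finite group $\Gamma_x$ of CR automorphisms, which acts effectively and fixes the point over $x$. Local computations are always made in such charts. Integrals over $M$ are orbifold integrals, so near $x$ they are the integrals in the chart divided by $|\Gamma_x|$.

Let $M$ and $G$ be as in Theorem \ref{MainTheorem}. We may assume that $G$ acts effectively. By averaging, we fix a $G$-invariant contact form $\theta$ of volume $1$. Let $I_x\supset\Gamma_x$ be the group of lifts to the chart of the elements of the stabilizer $G_x$. It acts by isometries of the Webster metric which preserve the Reeb field and the complex structure. So it acts faithfully, by rotations, on the contact plane at $x$. Hence $I_x$ is a closed subgroup of $U(1)$, and if $I_x\ne1$ its fixed set near $x$ is an arc of the Reeb orbit.

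If $G$ is finite, then $M/G$ is a CR orbifold with local groups $I_x$, and we replace $M$ by it. So we may assume that \emph{either $G$ is trivial or $\dim G>0$.} Define
$$w(x)=\frac{\#(G\cdot x)}{|\Gamma_x|},\qquad \Sigma=\{x:\ w(x)<\infty,\ I_x\neq1\}.$$

\begin{lemma}\label{LemmaSigma}
Both $\Sigma$ and $\Sigma/G$ are finite disjoint unions of circles, and $w$ is locally constant on $\Sigma$. If $\dim G>0$, every finite orbit lies in $\Sigma$. Suppose that $\Sigma\neq\emptyset$ and let $a=\min_\Sigma w$. If $G$ is trivial, then $a=1/q$ for an integer $q\geq2$, and $w=qa$ outside $\Sigma$.
\end{lemma}

\begin{proof}
If $\dim G>0$, the orbit of $x$ is finite exactly when the identity component of $G$ fixes $x$, and then $I_x=U(1)$. In both cases, therefore, $\Sigma$ is closed and coincides near each of its points $x$ with the fixed arc of $I_x$. The groups $G_x$ and $\Gamma_x$ are constant along this arc. If $G$ is trivial, $q$ is the largest order of a local group.
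\end{proof}

We call a measure \emph{admissible} if it is a nonzero $G$-invariant finite sum $\sum_x n_x|\Gamma_x|^{-1}\delta_x$ with $n_x$ positive integers. The masses of the admissible measures form a closed discrete set $\ci L\subset(0,\infty)$. By Lemma \ref{LemmaSigma}, the set $\ci M_c$ of admissible measures of mass $c$ is compact in the weak topology. We metrize this topology by the norm dual to bounded Lipschitz functions.

\vspace{3mm}

We shall use CR normal coordinates; see \cite{JL3} and the appendix of \cite{CMY1}. For each point $x$ of a chart there are a positive function $f_x$ with $f_x(x)=1$, and coordinates centered at $x$ with values in $\He$, in which
\begin{equation}\label{Normal}
L_{f_x^2\theta}=L_0+\ci E,\qquad \ci E=\sum_I e_IX_I,\qquad e_I=O(\rho^{2+|I|}).
\end{equation}
The sum is over products of at most two fields. The $e_I$ are smooth, and all the data depend smoothly on $x$ and on a frame at $x$. In these coordinates we write $\wt u=u/f_x$.

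Suppose now that $L$ is positive definite. Its Green function $\Gr$ is symmetric, smooth off the diagonal, and comparable to $d^{-2}$. In a small chart with group $\Gamma$ it has the form $\sum_{\gamma\in\Gamma}\wt\Gr(x,\gamma y)$, where $\wt\Gr$ is a positive fundamental solution of $L$ on the chart. The rescalings $r^2\wt\Gr(\delta_r\xi,\delta_r\eta)$ converge to $\Phi(\eta^{-1}\xi)$ off the diagonal as $r\to0$; see \cite{FS,SC}. By \cite[Proposition 5.2]{CMY1}, in CR normal coordinates at $x$,
\begin{equation}\label{GreenExpansion}
\Gr(\cdot,x)/f_x=|\Gamma_x|\,\Phi+m(x)+O(\rho).
\end{equation}
By \eqref{Normal} and the regularity estimates, the remainder may be differentiated. On a manifold, $m(x)$ is a positive multiple of the pseudohermitian mass. On an orbifold it is still bounded below, because the terms $\wt\Gr(x,\gamma x)$ with $\gamma x\neq x$ are positive. We set
\begin{equation}\label{N0}
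N_0=1+\frac{\max(0,-\inf m)}{\inf\Gr}.
\end{equation}

Finally, we recall the CR version of Struwe's decomposition \cite{St,G,GY}. Let $u_j\ge0$ tend weakly to zero in the Folland--Stein space $S^{1,2}$ of a closed CR three-manifold with $L>0$, and let $Lu_j-u_j^3\to0$ in the dual space. Then a subsequence is a finite sum of asymptotically orthogonal bubbles, up to an error which tends to zero in $S^{1,2}$. In particular
\begin{equation}\label{Struwe}
u_j^4\,dV\rightharpoonup S\sum_x n_x\delta_x,
\end{equation}
a finite sum with $n_x$ positive integers.

\section{Proof of Theorem \ref{MainTheorem}}

If the first eigenvalue of $L$ is zero, its positive eigenfunction is invariant and gives a contact form with $R=0$. If it is negative, the functional $\int uLu+\frac12\int u^4$ is coercive and has negative infimum on invariant functions. A nonnegative minimizer is a smooth positive solution of $Lu=-u^3$. If $G$ is trivial and $\Sigma=\emptyset$, then $M$ is a manifold and the theorem is in \cite{G,GY}.

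We exclude these cases and argue by contradiction. Thus we assume from now on that $L>0$ and that
\begin{equation}\label{H}
\text{$Lu=u^3$ has no positive $G$-invariant solution.}
\end{equation}

Let $\ci H$ be the space of invariant functions in $S^{1,2}(M)$, with $\N u^2=\int uLu$. Since $L^{-1}$ commutes with $G$, critical points in $\ci H$ of the functionals below solve the corresponding equations. On the Hilbert manifold $\ci S=\{u\in\ci H:\N u=1,\ u_+\ne0\}$ define
$$E(u)=\frac{\N u^4}{S\int u_+^4},\qquad \nu(u)=E(u)\,\frac{u_+^4\,dV}{\int u_+^4},\qquad E^c=\{u\in\ci S:E(u)<c\}.$$

\begin{lemma}\label{LemmaPS}
If $u_j\in\ci S$, $E(u_j)\to c$ and $\nabla E(u_j)\to0$, then a subsequence of $\nu(u_j)$ converges to an element of $\ci M_c$. In particular $\Sigma\ne\emptyset$ and $\inf E\ge a$.
\end{lemma}

\begin{proof}
Multiply $u_j$ by a constant so that $\N{u_j}^2=\int(u_j)_+^4$. Then $Lu_j-(u_j)_+^3\to0$ in the dual of $S^{1,2}(M)$, and $\nu(u_j)=S^{-1}(u_j)_+^4dV$. Testing with the negative part shows that it tends to zero in norm. By \eqref{H}, $u_j\rightharpoonup0$. By the Sobolev inequality, a subsequence tends to zero in $S^{1,2}_{\rm loc}$ away from finitely many points.

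Near one of them, $x$, lift $(u_j)_+$ to a chart and multiply it by a cutoff function. A small ball of the chart is CR equivalent to an open subset of $S^3$ with a CR structure close to the standard one: take Darboux coordinates, dilate, and cut off the deformation tensor. So \eqref{Struwe} applies, and the limit of $\nu(u_j)$ has mass $n_x/|\Gamma_x|$ at $x$. The limit is invariant, hence admissible.

The last assertion follows by applying this to a minimizing Palais--Smale sequence, and using Lemma \ref{LemmaSigma}.
\end{proof}

We next describe the solutions of slightly subcritical equations.

\begin{proposition}\label{PropBlowUp}
Let $u_j>0$ be invariant solutions of $Lu_j=u_j^{p_j}$, where $p_j=3-\tau_j$ and $0<\tau_j\to0$, and suppose that $\int u_j^{p_j+1}$ is bounded. Along a subsequence there are a nonempty $G$-invariant set of distinct points $x_1,\dots,x_N$, points $x_{i,j}\to x_i$ fixed by $I_{x_i}$ and permuted by $G$, and scales $\e_{i,j}\to0$, with the following properties. Put $\e_j=\e_{1,j}$, and let $d_j$ be the distance from $\{x_{1,j},\dots,x_{N,j}\}$.
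\begin{enumerate}
\item In CR normal coordinates at $x_{i,j}$, $\ \e_{i,j}\,\wt u_j\circ\delta_{\e_{i,j}}\to U$ in $C^\infty_{\rm loc}$.
\item $u_j$ is uniformly comparable to $\e_j(\e_j+d_j)^{-2}$, and $\tau_j=O(\e_j^2)$.
\item The limits $b_i=b\,|\Gamma_{x_i}|^{-1}\lim\e_{i,j}/\e_j$ exist and are positive. Away from the points $x_i$, $\ u_j/\e_j\to\sum_ib_i\Gr(\cdot,x_i)$ smoothly.
\item Put $\Gr_{il}=\Gr(x_i,x_l)$ for $i\ne l$ and $\Gr_{ii}=m(x_i)$. Then for every $i$
$$A_i:=\sum_l\Gr_{il}b_l\le0.$$
\end{enumerate}
Moreover $S^{-1}\int u_j^{p_j+1}\to\sum_i|\Gamma_{x_i}|^{-1}$, and this limit is at most $N_0$.
\end{proposition}

\begin{proof}
We omit the index $j$ and pass to subsequences freely. The Green representation bounds $H=\max u$ from below, so \eqref{H} and the regularity estimates give $H\to\infty$.

We shall twice use the following remark. Let $D$ be a ball or an annulus in a chart, and suppose that the maximum of $\operatorname{dist}(y,\de D)^2u(y)^{p-1}$ over $D$ tends to infinity. Let $y'$ be a maximum point. Then $u(y')\to\infty$, and $u\le Cu(y')$ on the ball of radius $u(y')^{-(p-1)/2}$ about $y'$. The Harnack inequality on this ball gives
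\begin{equation}\label{Picking}
\int_Du^p\ge c\,u(y')^{2-p}\ge c\,H^{2-p}.
\end{equation}

\emph{Step 1: peaks.} Take any sequence of points at which $u\ge cH$, and work in a chart about their limit. The rescalings of $u$ at these points are bounded, and they converge to a positive solution of $L_0V=V^3$ in $L^4$. A bubble has a unique maximum, which is nondegenerate. So we may move the points to nearby local maxima $x$ of $u$, which we call \emph{peaks}. In CR normal coordinates at $x$ we then have $\e^{2/(p-1)}\wt u\circ\delta_\e\to U$, where $u(x)=U(0)\e^{-2/(p-1)}$. Put
$$U_*=\e^{-2/(p-1)}U\circ\delta_{1/\e},\qquad \mu=\e^{2-2/(p-1)}.$$
Then $\mu$ is comparable to $H^{2-p}$, and $U_*\sim\mu b\Phi$ for $\rho\gg\e$.

Fix a small $r_0$, and let $r\le r_0$ be the largest radius such that $\wt u\le2U_*$ on $B_r$. Then $r/\e\to\infty$. The Harnack inequality and the rescaled regularity estimates give
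\begin{equation}\label{Derivatives}
|X_I\wt u|\le C_I\,\mu\,(\e+\rho)^{-2-|I|}\qquad\text{on }B_{r/2}.
\end{equation}

\emph{Step 2: a Pohozaev inequality.} Put $K=f_x^{-\tau}$ and $\psi=\Xi\wt u+\frac2{p-1}\wt u$. By \eqref{Normal} and \eqref{Derivatives}, both $\ci E\wt u$ and $\Xi\ci E\wt u$ are $O(\mu)$. Hence on $B_{r/2}$
\begin{equation}\label{Equations}
L_0\wt u=K\wt u^p+O(\mu),\qquad L_0\psi=pK\wt u^{p-1}\psi+(\Xi K)\wt u^p+O(\mu).
\end{equation}
Let $\e\le s\le r/2$. We apply Green's formula on $B_s$ and integrate $K\,\Xi(\wt u^{p+1})$ by parts, using $\operatorname{div}\Xi=4$. This gives
$$\W_s(\wt u,\psi)=-\frac2{p+1}\int_{B_s}(\tau K+\Xi K)\wt u^{p+1}+O\Big(\mu^2s^2+\frac{\mu^2}{s^2}\Big(\frac\e s\Big)^{2p-4}\Big).$$
Since $|\Xi K|\le C\tau\rho$ and $r_0$ is small,
\begin{equation}\label{Pohozaev}
\W_s(\wt u,\psi)+\frac\tau4\int_{B_s}\wt u^{p+1}\le C\mu^2s^2+C\frac{\mu^2}{s^2}\Big(\frac\e s\Big)^{2p-4}.
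\end{equation}

\emph{Step 3: $r$ is bounded away from zero.} Suppose that $r\to0$. The functions $u^*=r^2\mu^{-1}\wt u\circ\delta_r$ converge in $B_1\setminus\{0\}$ to an $L_0$-harmonic function bounded by $C\rho^{-2}$. By dominated convergence $\mu^{-1}\int_{B_r}\wt u^p\to b$. So, computing the flux, the limit is $b\Phi+h$ with $h$ harmonic in $B_1$.

The Green representation, restricted to the balls $B_{R\e}$ with $R$ large, shows that $h\ge0$. Take $s=\sigma r$ in \eqref{Pohozaev}, multiply by $r^2\mu^{-2}$, and let first $j\to\infty$ and then $\sigma\to0$. By \eqref{Wronskian} we get $2b\,h(0)\le0$. Hence $h\equiv0$.

Suppose that $r^2u^{p-1}$ is bounded on $B_{2r}\setminus B_{r/2}$. By the Harnack inequality, $u^*$ then converges to $b\Phi$ uniformly on $\de B_1$ as well. This is impossible, because $\wt u=2U_*$ somewhere on $\de B_r$.

Otherwise \eqref{Picking} applies to $D=B_{3r}\setminus B_{r/4}$ and gives $\int_Du^p\ge c\mu$. Adding the contribution of $D$ to the Green representation, we find $h\ge c>0$ on $B_{1/8}$. This is again a contradiction.

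\emph{Step 4: conclusion.} Apply Step 3 to a maximum point of $u$. It gives a point where $u\le CH^{2-p}$. Since $\inf\Gr>0$, the Green representation yields
\begin{equation}\label{TotalMass}
\int_Mu^p\le CH^{2-p}.
\end{equation}
If $u$ is unbounded near some point, \eqref{Picking} and \eqref{TotalMass} give points $y'$ in any fixed ball around it with $u(y')\ge cH$. Thus there is a peak in that ball. Each peak carries at least $cH^{2-p}$ of the integral in \eqref{TotalMass}, with a uniform constant $c$. So after finitely many extractions we have peaks $x_{i,j}$ with distinct limits $x_1,\dots,x_N$, and $u$ is locally bounded away from these limits. The set of limits is therefore $G$-invariant.

The scales of the peaks are comparable to each other, and the Harnack inequality gives $u\le C\mu$ on compact sets away from the $x_i$. By Steps 1 and 3, $x_{i,j}$ is the only maximum point of $u$ in a fixed ball of the chart at $x_i$. Hence it is fixed by $I_{x_i}$, and $G$ permutes the peaks.

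For fixed $s$, the first term of \eqref{Pohozaev} is $O(\mu^2)$, while $\int_{B_s}\wt u^{p+1}\ge c\mu^2\e^{-2}$. So $\tau=O(\e^2)$. Consequently $\e^\tau\to1$ and $\mu/\e\to1$. This proves (1) and the upper bound in (2). It also gives $\e_j^{-1}u^p\,dV\rightharpoonup\sum b_i\delta_{x_i}$. The Green representation now gives (3) and the lower bound in (2).

By (3) and \eqref{GreenExpansion}, near $x_i$
\begin{equation}\label{Limits}
\frac{\wt u}{\e_j}\to|\Gamma_{x_i}|b_i\Phi+A_i+O(\rho),\qquad \frac{\psi}{\e_j}\to-|\Gamma_{x_i}|b_i\Phi+A_i+O(\rho).
\end{equation}
Divide \eqref{Pohozaev} by $\e_j^2$ and let $j\to\infty$, then $s\to0$. By \eqref{Wronskian} we obtain (4).

The limit of $\int u^{p+1}$ follows from (1) and (2). Finally, (4) for an index $i$ with smallest $b_i$ gives $(N-1)\inf\Gr\le-m(x_i)$. So $N\le N_0$.
\end{proof}

In the situation of Proposition \ref{PropBlowUp}, let $D$ be the number obtained by counting $2$ for each orbit in $\{x_1,\dots,x_N\}$ which lies in $\Sigma$, and $4$ for each other orbit. Let $c=\sum_i|\Gamma_{x_i}|^{-1}$, which is the sum of $w$ over these orbits. By Lemma \ref{LemmaSigma}, $w\ge a$ on orbits of the first kind and $w\ge2a$ on those of the second kind. Hence
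\begin{equation}\label{Count}
D\le2\lfloor c/a\rfloor.
\end{equation}
Omitting $j$ again, we define
$$\bar l=\frac{\int u^{p+1}\log u}{\int u^{p+1}},\qquad g=\log u-\bar l,\qquad \ell(v)=\int u^pg\,v.$$
Part (2) of Proposition \ref{PropBlowUp} implies
\begin{equation}\label{Entropy}
\bar l=\log(1/\e)+O(1),\quad |g|\le C+2\log(1+d_j/\e),\quad \int u^{p+1}g^2\le C.
\end{equation}

\begin{proposition}\label{PropIndex}
For large $j$, the sum of the index and the nullity of the quadratic form
$$\N v^2-p\int u^{p-1}v^2+\e\,\ell(v)^2$$
on $\{v\in\ci H:\int u^pv=0\}$ is at most $D-1$.
\end{proposition}

\begin{proof}
Consider the eigenvalue problem in $\ci H$ for the form $\N v^2+\e\ell(v)^2$ with respect to $\int u^{p-1}v^2$. Its equation is
\begin{equation}\label{Eigen}
Lv=\lambda u^{p-1}v-\chi\,u^pg,\qquad\chi=\e\,\ell(v).
\end{equation}
Since $\ell(u)=0$, the function $u$ is an eigenfunction with $\lambda=1$. So we have to show that at most $D$ eigenvalues are less than or equal to $p$. Let $v$ be an eigenfunction with $0<\lambda\le p$ and $\int u^{p-1}v^2=1$. Then $\N v$ and $\ell(v)$ are bounded, and $\chi\to0$.

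\emph{Step 1: limits of eigenfunctions.} Local estimates on balls of radius $\e$ give $|v|\le C/\e$. For $\beta>4$ one has
$$\int\Gr(x,y)\,\e^{-3}(1+d_j(y)/\e)^{-\beta}\,dV(y)\le C\e^{-1}(1+d_j(x)/\e)^{-2}.$$
For $\beta=4$ the same holds with an extra factor $\log(2+d_j(x)/\e)$. Applying the Green representation twice to \eqref{Eigen}, and using \eqref{Entropy}, we get $|v|\le Cu$. Hence $\wt v$ satisfies the bounds \eqref{Derivatives} near each peak.

It follows that $\e_{i,j}\wt v\circ\delta_{\e_{i,j}}$ converges at the $i$-th peak to a function $V_i$ with $|V_i|\le CU$ and $L_0V_i=(\lim\lambda)U^2V_i$. By dominated convergence, the scalar products $\int u^{p-1}vv'$ of eigenfunctions converge to $\sum_i|\Gamma_{x_i}|^{-1}\int U^2V_iV_i'$. In particular not all the $V_i$ vanish. So either $\lambda\to1$ and $V_i\in\R U$, or $\lambda\to3$ and
$$V_i=c_i\Psi+\text{a translation mode}.$$

\emph{Step 2: in the second case all the $c_i$ vanish.} We have
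$$\int U^3\Psi=0,\qquad 3\int U^2\Psi=-b,\qquad\int U^3\Psi\log U=\frac S4.$$
These follow by differentiating $\int U_\e^4$, $\int U_\e^3$ and $\int U_\e^4\log U_\e$ at $\e=1$. By parity, the same integrals vanish when $\Psi$ is replaced by a translation mode, and these modes are orthogonal to $\Psi$. The rescalings of $g$ at each peak converge to $\log U$ plus a constant. Hence
\begin{equation}\label{Chi}
\ell(v)\to\frac S4\,\bar c,\qquad\bar c:=\sum_i|\Gamma_{x_i}|^{-1}c_i.
\end{equation}
The Green representation gives $v/\e\to-\sum_lb_lc_l\Gr(\cdot,x_l)$ away from the points. So near $x_i$
$$\wt v/\e\to-|\Gamma_{x_i}|b_ic_i\Phi-\sum_l\Gr_{il}b_lc_l+O(\rho).$$
Together with \eqref{Limits} and \eqref{Wronskian}, this gives at the $i$-th peak
\begin{equation}\label{Boundary}
\lim_{s\to0}\lim_{j\to\infty}\frac{\W_s(\wt v,\psi)}{\e^2}=|\Gamma_{x_i}|\,(\ci Bc)_i,
\end{equation}
where $c=(c_1,\dots,c_N)$ and $(\ci Bc)_i=-b_i\big(A_ic_i+\sum_l\Gr_{il}b_lc_l\big)$. The matrix $\ci B$ is symmetric, and
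\begin{equation}\label{Matrix}
c\cdot\ci Bc=-2\sum_ib_iA_ic_i^2+\frac12\sum_{i\ne l}b_ib_l\Gr_{il}(c_i-c_l)^2.
\end{equation}
Since $A_i\le0$ and $\Gr_{il}>0$ for $i\ne l$, the matrix $\ci B$ is positive semidefinite, and its kernel contains only constant vectors.

On the other hand, $L_0\wt v=K(\lambda\wt u^{p-1}\wt v-\chi\wt u^pg)+O(\e)$, and $\int|\Xi K|\wt u^p|\wt v|=O(\tau\e)=o(\e^2)$. Put $\kappa=\int U^2\Psi^2$. Green's formula and \eqref{Equations} give, for fixed $s$,
\begin{equation}\label{Interior}
\W_s(\wt v,\psi)=(\lambda-p)(\kappa c_i+o(1))-\chi\Big(\frac S4+o(1)\Big)+O(\e^2s^2)+o(\e^2).
\end{equation}

Divide the triple $(\lambda-p,\chi,\e^2)$ by its length, and let $(\bar\lambda,\bar\chi,\bar e)\ne0$ be a limit. Then $\bar\lambda\le0\le\bar e$. Since $\chi=\e\ell(v)$, \eqref{Chi} shows that $\bar\chi\bar c\ge0$, and that $\bar e=0$ if $\bar c\ne0$. By \eqref{Boundary} and \eqref{Interior},
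\begin{equation}\label{Reduced}
|\Gamma_{x_i}|^{-1}\Big(\bar\lambda\kappa c_i-\frac S4\bar\chi\Big)=\bar e\,(\ci Bc)_i\qquad\text{for all }i.
\end{equation}
Suppose that $c\ne0$. Multiplying by $c_i$ and summing, we get
$$\bar\lambda\kappa\sum_i|\Gamma_{x_i}|^{-1}c_i^2-\frac S4\bar\chi\bar c=\bar e\,c\cdot\ci Bc.$$
Both terms on the left are nonpositive and the right side is nonnegative. So $\bar\lambda=0$ and $\bar e\,\ci Bc=0$. Then \eqref{Reduced} gives $\bar\chi=0$, and hence $\bar e>0$. It follows that $\bar c=0$ and that $c$ is a constant vector. Thus $c=0$, a contradiction.

\emph{Step 3: counting.} By invariance, the $V_i$ along an orbit are determined by any one of them. The group $I_{x_i}$ fixes $x_{i,j}$, and in the rescaled coordinates its elements converge to the corresponding rotations of $z$. So $V_i$ is invariant under these rotations. If $x_i\in\Sigma$, this leaves only the span of $U$ and $\de_tU$. Otherwise $V_i$ lies in the span of $U$ and the three translation modes. The limits of $D+1$ orthonormal eigenfunctions would thus be orthonormal in a space of dimension at most $D$, which is impossible.
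\end{proof}

We now convert the index estimate into a statement on the sublevel sets of $E$. Let $P$ be a prime dividing $q=1/a$ if $G$ is trivial, and let $P=2$ otherwise. From here on, homology and cohomology have coefficients in $\Z/P$.

\begin{proposition}\label{PropVanishing}
Let $0<\alpha<\beta$ be numbers outside $\ci L$. Then $H_n(E^\beta,E^\alpha)=0$ in each of the following cases:
\begin{enumerate}
\item $\beta<ka$ and $n\ge2k-2$, for an integer $k\geq2$;
\item $\alpha>N_0$ and $n$ is arbitrary.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $s\ge0$ define $p$ by $\frac1{p+1}=\frac14+s$, so that $\tau=3-p$ is comparable to $s$. Put
$$F_s(u)=\log\frac{\N u^4}{S\N{u_+}_{L^{p+1}}^4}.$$
Then $F_0=\log E$. By H\"older's inequality, $F_s(u)$ is nondecreasing and concave in $s$. It is of class $C^2$ in $(s,u)$ for $s>0$. Given $0<s_0<s_1$, define on $\ci S$
$$\wt F(u)=\max_{s_0\le s\le s_1}\Big(F_s(u)-\frac{s}{\sqrt{s_1}}-s^2\Big).$$
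The maximum is attained at a unique point $s(u)$, which is continuous in $u$. So $\wt F$ is $C^1$, with $D\wt F(u)=DF_{s(u)}(u)$. Its closed sublevel sets are complete, and it satisfies the Palais--Smale condition because $s_0>0$. Moreover
\begin{equation}\label{Sandwich}
F_0-2\sqrt{s_1}\le F_{s(u)}-2\sqrt{s_1}\le\wt F\le F_{s(u)}\le F_{s_1}.
\end{equation}

A critical point of $\wt F$ is a multiple of a positive solution $u$ of $Lu=u^p$, with $s=s(u)$. Put $\ci N=\N u^2=\int u^{p+1}$. At such a solution, for $v$ with $\int u^pv=0$, a direct computation gives
\begin{gather*}
e^{F_s}=\frac{\ci N^{1-4s}}S,\qquad D^2F_s(v,v)=\frac4{\ci N}\Big(\N v^2-p\int u^{p-1}v^2\Big),\\
\de_sF_s=4(p+1)\bar l-4\log\ci N,\qquad D\de_sF_s(v)=\frac{4(p+1)^2}{\ci N}\,\ell(v),\\
\de_s^2F_s=-\frac{4(p+1)^3}{\ci N}\int u^{p+1}g^2.
\end{gather*}
Consider the critical points with $\wt F\le\log\beta$. By \eqref{Sandwich} they have bounded $\ci N$. So Propositions \ref{PropBlowUp} and \ref{PropIndex} apply to every sequence of them with $s\to0$.

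We claim that $s_0<s(u)<s_1$ for all of them, if $s_1$ is small and $s_0$ is small depending on $s_1$. Indeed, by \eqref{Entropy} and $\tau=O(\e^2)$, the derivative $\de_sF_s$ tends to $+\infty$ as $s\to0$, and it is $O(\log(1/s))$. The equality $s(u)=s_1$ would require $\de_sF_s\ge s_1^{-1/2}$, which is false for small $s_1$. The equality $s(u)=s_0$ would require $\de_sF_s\le s_1^{-1/2}+2s_0$, which is false for fixed $s_1$ and small $s_0$.

By the implicit function theorem, $\wt F$ is therefore $C^2$ near these critical points. Its Hessian is Fredholm and equals
$$D^2\wt F(v,v)=D^2F_s(v,v)+\frac{(D\de_sF_s(v))^2}{2-\de_s^2F_s}.$$
By \eqref{Entropy}, the last term is at least $c\,\ell(v)^2$ with $c>0$ uniform, and $c\gg\e$. So $\frac{\ci N}4D^2\wt F$ dominates the form of Proposition \ref{PropIndex}. Using \eqref{Sandwich} and \eqref{Count}, we conclude the following as $s_1\to0$. For each of these critical points there is $c\in\ci L$, with $c\le N_0$, such that $\wt F=\log c+o(1)$ and the index plus the nullity is at most $2\lfloor c/a\rfloor-1$.

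Now let $z$ be a relative $n$-cycle of $(E^\beta,E^\alpha)$. Choose $\delta>0$ such that $F_0<\log\beta-2\delta$ on the support of $z$ and $F_0<\log\alpha-2\delta$ on that of $\de z$. Take it so small that neither $[e^{-2\delta}\alpha,\alpha]$ nor $[e^{-2\delta}\beta,\beta]$ meets $\ci L$. Since $F_{s_1}\to F_0$ uniformly on compact sets, \eqref{Sandwich} shows that for small $s_1$ the pair
\begin{equation}\label{Pair}
\big(\{\wt F<\log\beta-\delta\},\ \{\wt F<\log\alpha-\delta\}\big)
\end{equation}
contains $(z,\de z)$ and is contained in $(E^\beta,E^\alpha)$. Both levels in \eqref{Pair} are regular, and the critical points between them have $\alpha<c<\beta$.

In case (2) there are no such critical points, so the pair \eqref{Pair} has trivial homology. In case (1) their index plus nullity is at most $2k-3$. By the perturbation theorem of Marino and Prodi \cite{MP}, a $C^2$-small change of $\wt F$ near the critical set leaves finitely many critical points, all nondegenerate and of index at most $2k-3$. By Morse theory, $H_n$ of the pair \eqref{Pair} vanishes for $n\ge2k-2$. In both cases $z$ is a relative boundary.
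\end{proof}

Fix a component $C$ of $\Sigma/G$ on which $w=a$, and identify it with $\R/\Z$. For an orbit $y\in C$ let $\nu_y=\sum_{x\in y}|\Gamma_x|^{-1}\delta_x$, which is an admissible measure of mass $a$.

Let $\ci B_k$ be the space of probability measures on $C$ supported on at most $k$ points. If $\sigma\in\ci B_k\setminus\ci B_{k-1}$ has atoms $y_1,\dots,y_k$, put
$$\nu_\sigma=\sum_i\nu_{y_i}\in\ci M_{ka},\qquad \varsigma(\sigma)=\sum_iy_i\in\R/\Z.$$
Let $\omega_0\in H^1(\R/\Z)$ be the class of the connected $P$-fold covering.

\begin{lemma}\label{LemmaClass}
For every $k$ there are an open neighborhood $\ci O_k$ of $\ci M_{ka}$ in the space of nonnegative measures, and a class $\omega\in H^1(\ci O_k)$, whose pullback under $\sigma\mapsto\nu_\sigma$ is $\varsigma^*\omega_0$.
\end{lemma}

\begin{proof}
By the continuity of \v Cech cohomology, it suffices to construct a principal $\Z/P$-bundle on the compact set $\ci M_{ka}$ with the required pullback.

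If $\dim G>0$, admissible measures are supported in $\Sigma$. So the sum, with multiplicity, of the orbits lying in $C$ is a continuous map $\ci M_{ka}\to\R/\Z$, and we pull back $\omega_0$.

Let $G$ be trivial. For small $r$ let $T_r$ be the tubular neighborhood of $C$ of radius $r$, with projection $\pi$ onto $C$. The sets $\ci U_r$ of measures in $\ci M_{ka}$ with no atom on $\de T_r$ form an open cover. On $\ci U_r$, and on $\ci U_r\cap\ci U_{r'}$ for $r<r'$, define
$$\alpha_r(\nu)=\sum_{y\in T_r}q\,\nu(\{y\})\,\pi(y),\qquad\beta_{rr'}(\nu)=\sum_{y\in T_{r'}\setminus T_r}\nu(\{y\})\,\pi(y).$$
The coefficients are integers, because the points of $C$ have local group of order $q$ and the other points of the tube are regular. Hence $\alpha_r$ and $\beta_{rr'}$ are continuous maps to $\R/\Z$. They satisfy
$$\alpha_{r'}=\alpha_r+q\beta_{rr'},\qquad\beta_{rr''}=\beta_{rr'}+\beta_{r'r''}.$$
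The bundles $\{(\nu,\xi)\in\ci U_r\times\R/\Z:\ P\xi=\alpha_r(\nu)\}$ are therefore glued by the maps $\xi\mapsto\xi+\frac qP\beta_{rr'}(\nu)$. Since $\alpha_r(\nu_\sigma)=\varsigma(\sigma)$ and $\beta_{rr'}(\nu_\sigma)=0$, the resulting bundle has the required pullback.
\end{proof}

For $y\in C$ let $\varphi_{y,\e}$ be the sum, over $x\in y$, of the bubble $U_\e$ multiplied by a fixed cutoff function of $\rho$, written in the pseudohermitian normal coordinates of $\theta$ at $x$. These coordinates are canonical up to a rotation of $z$ \cite{JL3}, and $U$ is invariant under rotations. So $\varphi_{y,\e}$ is well defined, $G$-invariant and continuous in $y$. Let $\iota_\e(\sigma)\in\ci S$ be the normalization of $\int\varphi_{y,\e}\,d\sigma(y)$. This defines compatible continuous maps $\iota_\e:\ci B_k\to\ci S$.

\begin{lemma}\label{LemmaTest}
Let $\e_j\to0$ and $\sigma_j\in\ci B_k$. Then $\limsup E(\iota_{\e_j}\sigma_j)\le ka$. If $E(\iota_{\e_j}\sigma_j)\to ka$, then $\sigma_j\notin\ci B_{k-1}$ for large $j$, and $\nu(\iota_{\e_j}\sigma_j)-\nu_{\sigma_j}\to0$.
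\end{lemma}

\begin{proof}
Along a subsequence the weights of $\sigma_j$ converge to $t_1,\dots,t_k$, and its atoms split into clusters. Orbits in the same cluster are at distance $O(\e_j)$, and orbits in different clusters are at distance much larger than $\e_j$.

After rescaling, the $h$-th cluster converges to $V_h=\sum t_iU_i$, where the $U_i$ are translates of $U$. We discard the terms with $t_i=0$, and let $n_h$ be the number of remaining terms. Put $\ci A_h=\int V_hL_0V_h$ and $\ci V_h=\int V_h^4$. Different clusters are asymptotically orthogonal, so
$$E(\iota_{\e_j}\sigma_j)\to\frac aS\,\frac{(\sum_h\ci A_h)^2}{\sum_h\ci V_h}\le\frac aS\sum_h\frac{\ci A_h^2}{\ci V_h}.$$
Following \cite{BC}, let $s_i=t_iU_i/V_h$, so that $\sum s_i=1$ in each cluster. Then $\ci A_h=\int V_h^2\sum s_iU_i^2$. By the Cauchy--Schwarz and Jensen inequalities,
$$\frac{\ci A_h^2}{\ci V_h}\le\int\Big(\sum s_iU_i^2\Big)^2\le\sum\int s_iU_i^4\le n_hS,$$
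and the last inequality is strict if $n_h\ge2$. So the limit of the energy is at most $ka$.

Equality forces $k$ clusters, each with a single nonzero term. It also forces $\ci A_i/\ci V_i=t_i^{-2}$ to be independent of $i$. Then all the orbits carry the same part of the $L^4$ norm in the limit, which is the last assertion.
\end{proof}

By a theorem of Carath\'eodory \cite{C}, the first $k$ Fourier coefficients map $\ci B_k$ homeomorphically onto the boundary of a convex body in $\C^k$. So $\ci B_k$ is a sphere of dimension $2k-1$. We denote its fundamental class by $[\ci B_k]$.

\begin{lemma}\label{LemmaDuality}
Let $k\ge2$ and let $Z'\subset\ci B_k\setminus\ci B_{k-1}$ be compact. Then the boundary of
$$\varsigma^*\omega_0\cap[\ci B_k]\in H_{2k-2}(\ci B_k,\ci B_k\setminus Z')$$
is the image in $H_{2k-3}(\ci B_k\setminus Z')$ of a nonzero multiple of $[\ci B_{k-1}]$.
\end{lemma}

\begin{proof}
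The pair $(\ci B_k,\ci B_{k-1})$ is semialgebraic, so $\ci B_{k-1}$ has arbitrarily small open regular neighborhoods $\ci R$. Rotating the uniform measure on a regular $k$-gon by $1/k$ gives a loop in $\ci B_k\setminus\ci B_{k-1}$ on which $\varsigma$ has degree one. Choose $\ci R$ disjoint from this loop and from $Z'$. By naturality it suffices to treat $Z'=\ci B_k\setminus\ci R$.

On this set $\varsigma^*\omega_0\ne0$, so its Poincar\'e dual in $H_{2k-2}(\ci B_k,\ci R)$ is not zero. Since $H_{2k-2}(\ci B_k)=0$, the boundary of this dual is a nonzero element of $H_{2k-3}(\ci R)$. That group is generated by $[\ci B_{k-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Let $k_0$ be the least integer with $k_0a>N_0$, and consider $1\le k\le k_0$. Let $\zeta_t$ be the negative gradient flow of $E$ on $\ci S$. It exists for all $t\ge0$, because $\nabla E$ is bounded and Lipschitz on sublevel sets. For $\eta>0$ put
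$$W_k=E^{ka+\eta},\qquad Z_k=\{u\in W_k:E(\zeta_1u)\ge ka-\eta\},\qquad O_k=W_k\cap\nu^{-1}(\ci O_k).$$
The set $Z_k$ is closed in $W_k$. The flow preserves both $E^{ka-\eta}$ and $W_k\setminus Z_k$, and $\zeta_1$ maps the second set into the first. So the inclusion $E^{ka-\eta}\subset W_k\setminus Z_k$ is a homotopy equivalence.

If $u\in Z_k$, then $\int_0^1\N{\nabla E(\zeta_tu)}^2dt\le2\eta$. So $u$ is within distance $\sqrt{2\eta}$ of a point where $\N{\nabla E}\le\sqrt{2\eta}$ and $|E-ka|\le\eta$. By Lemma \ref{LemmaPS}, $Z_k\subset O_k$ for small $\eta$. By excision,
$$H_*(W_k,E^{ka-\eta})\cong H_*(W_k,W_k\setminus Z_k)\cong H_*(O_k,O_k\setminus Z_k).$$
Thus the class $\nu^*\omega\in H^1(O_k)$ acts on this group by cap product.

We fix $\eta<a/3$ so small that in addition $k_0a-\eta>N_0$ and $[ka-\eta,ka+\eta]\cap\ci L=\{ka\}$ for all $k\le k_0$. By Lemma \ref{LemmaTest}, after decreasing $\eta$ we can fix $\e$ so that $\iota=\iota_\e$ has the following two properties for all $k\le k_0$. First, $\iota(\ci B_k)\subset W_k$. Second, the open set
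$$D_k=\{\sigma\in\ci B_k:E(\iota\sigma)>ka-2\eta\}$$
is disjoint from $\ci B_{k-1}$, and for $\sigma\in D_k$ the segment from $\nu(\iota\sigma)$ to $\nu_\sigma$ lies in $\ci O_k$. Therefore $\iota^{-1}(Z_k)\subset D_k$ and $\iota(D_k)\subset O_k$. By Lemma \ref{LemmaClass},
\begin{equation}\label{Pullback}
\iota^*\nu^*\omega=\varsigma^*\omega_0\qquad\text{on }D_k.
\end{equation}

We prove by induction on $k\le k_0$ that
\begin{equation}\label{Induction}
\iota_*[\ci B_k]\ne0\qquad\text{in }H_{2k-1}(W_k,E^{ka-\eta}).
\end{equation}
For $k=1$ we have $E^{a-\eta}=\emptyset$ by Lemma \ref{LemmaPS}. So $Z_1=O_1=W_1$ and $D_1=\ci B_1=C$. By \eqref{Pullback}, the class $\nu^*\omega$ does not vanish on $\iota_*[\ci B_1]$.

Let $k\ge2$, and assume \eqref{Induction} for $k-1$. Then $\iota_*[\ci B_{k-1}]$ is nonzero in $H_{2k-3}(W_{k-1})$. By Proposition \ref{PropVanishing}(1),
$$H_{2k-2}(E^{ka-\eta},W_{k-1})=0.$$
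So this class remains nonzero in $H_{2k-3}(E^{ka-\eta})\cong H_{2k-3}(W_k\setminus Z_k)$. Now apply Lemma \ref{LemmaDuality} to $Z'=\iota^{-1}(Z_k)$. By \eqref{Pullback} and the naturality of the cap product,
$$\de\big(\nu^*\omega\cap\iota_*[\ci B_k]\big)=\lambda\,\iota_*[\ci B_{k-1}]\qquad\text{in }H_{2k-3}(W_k\setminus Z_k),$$
with $\lambda\neq0$ in $\Z/P$. The right side is not zero, and this proves \eqref{Induction}.

For $k=k_0$, however, the group in \eqref{Induction} vanishes by Proposition \ref{PropVanishing}(2). So \eqref{H} is false. There is a positive invariant solution $u$ of $Lu=u^3$, and $u^2\theta$ is the required contact form.
\end{proof}

\begin{remark}
When $L>0$ and $\Sigma\ne\emptyset$, assumption \eqref{H} was used only for solutions of energy at most $k_0a+\eta$, with $\eta$ as small as we please. Hence the infimum of $E$ over the invariant solutions is at most $N_0+a$. By \eqref{N0}, the negative part of the mass thus controls how far above the concentration level $a$ one must go to find a solution.
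\end{remark}

\end{document}
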